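# Explicit Rigid Matrices beyond the Untouched Minor Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a new lower bound on matrix rigidity, the number of entries that must be changed to bring a matrix down to rank $r$. For explicit $n\times n$ matrices over the real or complex numbers, the best known bound has been $\Omega\big(\frac{n^2}{r}\log\frac nr\big)$ since the 1990s. We improve it by a factor of $(\log\log\min\{r,n/r\})^{1/5}$, for every rank from polylogarithmic in $n$ to a small constant multiple of $n$. Our matrices have integer entries of $O(\log n)$ bits and are computable in deterministic polynomial time. The changes may have arbitrary positions and magnitudes.

The bound follows from a structure theorem. A complex matrix of rank $r$ with a $T/r$ fraction of non-zero entries, where $r\ge T^{40}$, has a zero submatrix on an $e^{-o(T)}$ fraction of its rows and columns. The exponent previously known was $O(T)$.

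**Keywords:** Matrix rigidity, sparse and low-rank matrices, incoherence, hard thresholding.

## 1 Introduction

A matrix is rigid if it is not the sum of a low-rank matrix and a sparse one. Valiant [Val77] introduced the notion as a route to circuit lower bounds, and it has since been tied to communication complexity and data structures [Lok09, DGW19]. Almost all matrices are highly rigid. The difficulty is to exhibit one.

Write $\mathcal R_M(r)$ for the least number of non-zeros of $S$ in a decomposition $M=L+S$ over $\mathbb C$ with $\operatorname{rank}L\le r$. Call $M$ explicit if its entries are rational and can be written down in deterministic polynomial time. The benchmark for explicit matrices is
$$\mathcal R_M(r)=\Omega\Big(\frac{n^2}{r}\log\frac nr\Big),\tag{1}$$
which goes back to [Fri93, PR94, SSS97]. With fewer changes, some $(r+1)\times(r+1)$ submatrix is left untouched, and $M$ is chosen to make this submatrix non-singular. Counting positions cannot give more, because a random pattern with a constant factor more changes touches every such submatrix. Improving (1) by any unbounded factor is a long-standing open problem [Lok09, DGW19].

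In this paper we solve this problem in characteristic zero. Our proof has parallels with the analysis of non-convex robust PCA by Netrapalli, Niranjan, Sanghavi, Anandkumar and Jain [NNS+14]. They separate a low-rank matrix from a sparse one by alternating spectral projection with hard thresholding. They control the interaction of the two parts entrywise, using incoherence and walks in the support graph, and they work in stages to avoid any dependence on conditioning. We use similar ingredients to show that a decomposition does not exist.

### 1.1 Summary of Contributions

Our first result is an explicit matrix, for each $n$ and each $r$ with $(\log n)^{80}\le r\le n/C$, such that
$$\mathcal R_M(r)=\Omega\Big(\frac{n^2}{r}\,\log\frac nr\,\big(\log\log\min\{r,n/r\}\big)^{1/5}\Big).$$
To our knowledge, this is the first asymptotic improvement of (1) for explicit matrices over $\mathbb Q$, $\mathbb R$ or $\mathbb C$.

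Our second result concerns matrices that are both sparse and of low rank. Lovett [Lov16] conjectured that a real matrix of rank $r$ and density $T/r\le1/2$ has a zero submatrix on an $e^{-O(\sqrt T)}$ fraction of its rows and columns. For unrestricted entries, the known exponent was $O(T)$. We obtain $o(T)$ whenever $r\ge T^{40}$. This falls short of the conjecture, but it suffices to pass (1).

**Overview of our techniques:** We take $M$ of rank $r+1$, so that $S=M-L$ is itself of low rank, and we look for a large zero submatrix of $S$. The main obstacle is that the entries of $S$ may lie on arbitrarily many scales, while a spectral estimate on $S$ sees only the largest.

We therefore never estimate $S$ itself. We use only its support graph and the projection $K$ onto its column space, made incoherent by rescaling the rows. First, we reweight rows and columns until the density cannot be lowered cheaply. The support graph is then an expander. A count of short walks shows that $K$, restricted to the support of a typical column, has few large eigenvalues. We remove them by alternating a rank-one spectral step with hard thresholding of a row of $K$. Next, we pass to columns whose removed parts all lie in one small set. Finally, we run through geometrically spaced thresholds and find a sample size at which these columns are mostly linearly dependent. Columns in the span of a few sparse columns vanish together on many rows.

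### 1.2 Related Work

Bounds stronger than (1) are known under weaker notions of explicitness. The constructions use algebraic numbers of exponential degree [Lok06], linearly many random bits [GT16], or, over finite fields, an NP oracle [AC19, BHPT20]. Stronger bounds also hold when the changes have small magnitude [KR98]. Dvir, Golovnev and Weinstein [DGW19] showed that certain unproved data structure lower bounds would improve (1) for a matrix constructed with an NP oracle. In the other direction, the Walsh–Hadamard and Fourier matrices are not rigid enough for Valiant's program [AW17, DL19].

The closest work concerns sparse low-rank matrices. The reduction from rigidity to zero submatrices is due to Lovett [Lov16], who observed that his conjecture would square the logarithm in (1). A sampling argument gives the exponent $O(T)$; see Singer and Sudan [SS22]. Hunter, Milojević, Sudakov and Tomon [HMST24] proved the conjectured bound for non-negative integer matrices, with the average entry in place of the density. Their bound therefore depends on the sizes of the entries, and ours does not.

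Several of our tools are borrowed. The reweighting is an entropic form of the density arguments in [Lov16, HMST24]. The row scaling is in the tradition of [Bar98, For02], and the version we need is essentially that of [CLM+15]. Scaling was used to bound the rank of sparse configurations in [BDWY11, DSW14]. Our conditioning step is a form of cell sampling [PTW10]. As in [NNS+14], we use geometrically spaced thresholds and avoid any dependence on conditioning.

## 2 Algorithm

This section describes the rigid matrix and a procedure that finds a zero submatrix. The procedure is a device for the proof and need not be efficient. Logarithms are natural unless a base is shown.

**The matrix:** Given $r<n$, let $P$ be the least prime in $(n,2n]$. Let $U$ be the $n\times(r+1)$ integer matrix with entries $U_{xj}=x^j\bmod P\in\{0,\dots,P-1\}$, for $1\le x\le n$ and $0\le j\le r$. Put
$$M_{n,r}=UU^\top,$$
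with the product taken over the integers. Its entries lie between $0$ and $4n^3$.

**Notation:** Let $S$ have row set $X$, column set $Y$, rank at most $r$ and density at most $T/r$. Let $B$ be the indicator matrix of its support, and let $Z_y\subseteq X$ be the support of column $y$. For a distribution $\mu$, let $D(\mu)$ be its relative entropy with respect to the uniform distribution. For distributions $\mu$ on $X$ and $\nu$ on $Y$, define
$$\Phi(\mu,\nu)=r\,\mathbb E_{\mu\times\nu}B+\lambda D(\mu)+\lambda D(\nu).\tag{2}$$

Once $\mu$ is chosen, we give $X$ the measure $m=r\mu$. All integrals are with respect to $m$. We identify an operator on $L^2(m)$ with its kernel, and $\|\cdot\|_F$ is the Hilbert–Schmidt norm. For a projection $K$ and a set $E\subseteq X$, put
$$K_E=1_EK1_E,\qquad \mathcal E(E)=\|K_E\|_F^2=\int_E\!\int_E|K(x,x')|^2 .$$
We call $\mathcal E(E)$ the *energy* of $E$. Hard thresholding row $x$ of $K$ at level $\zeta$ leaves the support
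$$N(x)=\{x':|K(x,x')|\ge\zeta\}.$$
For a set $Q$ of rows, let $N(Q)=\bigcup_{x\in Q}N(x)$.

**Parameters:** We set
$$\ell=\Big\lfloor\min\Big\{\sqrt T,\tfrac12\log r\Big\}\Big\rfloor,\qquad q=e^{-2\ell},\qquad \zeta=\frac1{8T},\qquad \lambda=c_0(\log\ell)^{1/5},$$
$$\kappa=32\lambda^2,\qquad \beta=\frac1{32\kappa},\qquad J=\lceil128\kappa^2\rceil,\qquad b=10^8\lambda J .$$
For $\lambda\ge1$ we have $b=O(\lambda^5)$. We fix the absolute constant $c_0>0$ so that $e^{4b}\le\sqrt\ell$ whenever $\lambda\ge1$.

> **Algorithm 1: Finding a zero submatrix of $S$**
>
> 1. Choose $(\mu,\nu)$ minimizing $\Phi$.
> 2. Keep a set $X'$ of rows with $\mu(X')\ge1/2$. Rescale them so that the projection $K$ onto the column space has $K(x,x)\le3$.
> 3. Draw pools $\Lambda_1,\dots,\Lambda_J$, each of $\lceil rT\rceil$ independent samples from $\mu$. Let $\Lambda$ be their union.
> 4. For each column $y$ with $m(Z_y)\le2T$ and $\mathcal E(Z_y)\le\kappa$, set $E=Z_y$ and $a(y)=\emptyset$. For $j=1,\dots,J$, as long as $\|K_E\|>1/2$:
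>    - *Spectral step.* Let $\varphi$ be a top unit eigenfunction of $K_E$.
>    - *Thresholding step.* Find $x\in\Lambda_j$ with $\int_{N(x)}|\varphi|^2\ge\beta$, and give up on $y$ if there is none. Add $x$ to $a(y)$ and remove $N(x)$ from $E$.
> 5. Draw $y\sim\nu$ and hide $a(y)$ in a random subset of $\Lambda$ of density $q$. Let $\nu'$ be the conditional law of $y$ given the resulting set.
> 6. Draw a suitable number of columns from $\nu'$. Return the rows of $X'$ on which they all vanish, and the columns that lie in their span on $X'$.

## 3 Analysis

We now state our results, beginning with the rigidity bound.

**Theorem 1 (Rigidity).** *There are absolute constants $c,C>0$ such that, whenever $r\ge1$ and $(\log n)^{80}\le r\le n/C$,*
$$\mathcal R_{M_{n,r}}(r)\ \ge\ c\,\frac{n^2}{r}\,\log\frac nr\,\big(\log\log\min\{r,n/r\}\big)^{1/5}.$$

**Remark (range of ranks):** For $r=n^\gamma$ with fixed $0<\gamma<1$, the gain over (1) is of order $(\log\log n)^{1/5}$. For $r=\epsilon n$ it is of order $(\log\log\frac1\epsilon)^{1/5}$. The matrix depends on $r$. The bound remains far from the $n^{1+\Omega(1)}$ changes at nearly linear rank that Valiant's circuit bounds require.

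**Remark (fields):** Every finitely generated field of characteristic zero embeds in $\mathbb C$, so the theorem holds over all fields of characteristic zero. We make no claim about finite fields.

Theorem 1 is a consequence of a result about complex matrices $S$, of any dimensions, that satisfy the following conditions.

- **(L1)** The rank of $S$ is at most $r$.
- **(S1)** At most a $T/r$ fraction of the entries of $S$ are non-zero, and $r\ge T^{40}$.

There is no assumption on incoherence, on conditioning, or on the number of non-zeros in any one row or column.

**Theorem 2 (Zero Submatrices).** *There is an absolute constant $C_1$ with the following property. If $T\ge C_1$ and $S$ satisfies (L1) and (S1), then $S$ has an all-zero submatrix containing at least an*
$$\exp\Big(-\frac{C_1T}{(\log\min\{T,\log r\})^{1/5}}\Big)$$
*fraction of the rows and at least the same fraction of the columns.*

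### 3.1 Proof Sketch

We outline the proof of Theorem 2. Complete proofs of both theorems are in the appendices.

**Step I: Reduce to an expanding support and an incoherent column space.** The minimizer of (2) has relative entropy at most $T/\lambda$, which is the exponent we are aiming for. Second-order optimality bounds the norm of the centered support matrix by $\lambda/r$. Rescaling rows makes $K$ incoherent without enlarging any support.

**Step II: Remove the large eigenvalues from each column.** The average of $\mathcal E(Z_y)$ counts two-step walks in the support graph, weighted by $|K|^2$. By Step I it is $O(\lambda^2)$, although $Z_y$ may have measure about $T$. Each round of line 4 lowers the energy by at least $\beta/4$. After $J$ rounds, the restriction of $K$ to what remains has norm at most $1/2$.

**Step III: Confine the removed parts.** Under $\nu'$, every removed part lies in one small set $H$. Define the *load* of a row by
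$$p(x)=\nu'\{y:x\in Z_y\}.$$
Rows of very large load carry little of the support. Otherwise, discarding them would improve on the minimum of $\Phi$.

**Step IV: Find a scale at which the rank collapses.** For a sample size $k$, split the rows into
$$X_{\rm hi}=\{p>b/k\},\qquad X_{\rm mid}=\{1/(bk)\le p\le b/k\},\qquad X_{\rm lo}=\{p<1/(bk)\}.$$
The following lemma is the main estimate. It does not involve the coefficients of linear combinations of columns, so the scales of the entries play no role.

**Lemma 1.** *Let $K$ be an orthogonal projection on $L^2(m)$ with $K(x,x)\le3$. For each $y$ in the support of $\nu'$, suppose that $f_y$ lies in the range of $K$ and vanishes outside $Z_y$, and that $\|K_{Z_y\setminus H}\|\le1/2$. Let $k\ge2b$, and let $y_1,\dots,y_k$ be independent samples from $\nu'$. Then $s=\dim\operatorname{span}(f_{y_1},\dots,f_{y_k})$ satisfies*
$$\mathbb E s\le 6\,m(H\cup X_{\rm hi})+2ke^{2b}\big(\mathbb E_{y\sim\nu'}\mathcal E(Z_y\cap X_{\rm mid})\big)^{1/2}+2k\Big(3k\int_{X_{\rm lo}}p^2\Big)^{1/2}.$$

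Averaging over $\ell$ geometrically spaced values of $k$ gives one for which the right side is at most $k/4$. Most columns under $\nu'$ then lie in the span of fewer than $k$ sparse columns, which yields the zero submatrix.

## 4 Conclusion

We have given explicit matrices whose rigidity in characteristic zero exceeds the untouched minor bound by an unbounded factor. The proof compares the support graph of a sparse low-rank matrix with the incoherent projection onto its column space.

The gain is small because of the factor $e^{2b}$ in Lemma 1. It would be interesting to replace this factor by a polynomial in $b$, as a step toward Lovett's conjecture. Other open directions are finite fields, full-rank matrices such as Hadamard matrices, and rectangular matrices with target rank proportional to their width.

## A Proof of Theorem 1

We follow Lovett's reduction, using Theorem 2 in place of his conjecture.

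Any $r+1$ rows of $U$ form a Vandermonde matrix modulo $P$ with distinct nodes, so their determinant is a non-zero integer. Hence every $(r+1)\times(r+1)$ submatrix of $M=M_{n,r}$ is non-singular. Also $\operatorname{rank}M=r+1$.

Put
$$h=\log(n/r),\qquad g=(\log\log\min\{r,n/r\})^{1/5},\qquad T=\frac{hg}{4C_1}.$$
If $C$ is large enough, then $g\ge1$ and $\max\{C_1,\sqrt h\}\le T\le h^2$. It follows that $T^{40}\le(\log n)^{80}\le 3r$ and that
$$(\log\min\{T,\log3r\})^{1/5}\ge g/2 .$$

Suppose that $M=L+S$, where $\operatorname{rank}L\le r$ and $S$ has at most $Tn^2/(3r)$ non-zeros. Then $\operatorname{rank}S\le3r$. By Theorem 2 with rank parameter $3r$, the matrix $S$ has a zero submatrix with both sides at least
$$ne^{-2C_1T/g}=ne^{-h/2}=\sqrt{nr}>r .$$
So $L$ agrees with $M$ on an $(r+1)\times(r+1)$ submatrix, contradicting $\operatorname{rank}L\le r$. This proves the theorem with $c=1/(12C_1)$. ∎

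## B Proof of Theorem 2

Throughout, $T$ exceeds a sufficiently large absolute constant. Since $r\ge T^{40}$, the parameters of Section 2 satisfy
$$19\log T\le\ell\le\sqrt T,\qquad qr\ge1,\qquad 1\le\lambda\le\kappa\le J\le b\le\tfrac18\log\ell .\tag{3}$$

The function $\Phi$ is continuous on a compact set, so it has a minimizer $(\mu,\nu)$, which we fix. The uniform distributions show that $\Phi(\mu,\nu)\le T$. Define the degrees
$$d(x)=r\,\mathbb E_{y\sim\nu}B(x,y),\qquad d(y)=m(Z_y).$$
They have a common mean $\bar d\le T$. The first lemma records what optimality gives.

**Lemma 2.** *The distributions $\mu$ and $\nu$ have full support, and the following hold.*

1. *$D(\mu),D(\nu)\le T/\lambda$.*
2. *$\mu(x)=|X|^{-1}e^{(\tau-d(x))/\lambda}$ for some $\tau\le T$. Consequently $\mu\{d\ge T+u\}\le e^{-u/\lambda}$ for $u\ge0$, and $\mathbb E_\mu d^2\le4T^2$. The same statements hold for $\nu$.*
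3. *Let $B_0(x,y)=B(x,y)-(d(x)+d(y)-\bar d)/r$. For all real functions $f$ and $g$,*
$$\big|\mathbb E_{\mu\times\nu}[f(x)g(y)B_0(x,y)]\big|\le\frac\lambda r\,\|f\|_{L^2(\mu)}\|g\|_{L^2(\nu)} .$$

*Proof.* All three terms of $\Phi$ are non-negative, which gives part 1.

For fixed $\nu$, the unique minimizer of $\mathbb E_\mu d+\lambda D(\mu)$ is the Gibbs distribution in part 2, which has full support. Taking logarithms and averaging gives $\tau=\bar d+\lambda D(\mu)\le T$. Summing the formula over $\{d\ge T+u\}$ gives the tail bound. Hence $\mathbb E_\mu d^2\le2T^2+4\lambda^2\le4T^2$. The argument for $\nu$ is symmetric.

For part 3, first let $f$ and $g$ have mean zero. The second derivative of $\Phi(\mu(1+\epsilon f),\nu(1+\epsilon g))$ at $\epsilon=0$ is non-negative, so
$$2r\,\mathbb E[fgB]+\lambda\|f\|^2+\lambda\|g\|^2\ge0 .$$
Rescaling $f$ and changing its sign gives $|\mathbb E[fgB]|\le(\lambda/r)\|f\|\|g\|$. For general $f$ and $g$, use the identity $\mathbb E[fgB_0]=\mathbb E[(f-\mathbb Ef)(g-\mathbb Eg)B]$. ∎

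The next lemma makes the column space incoherent. It is a known type of statement [CLM+15], and we include a proof. For a space $V$ of functions on $X$, let $V_E$ be the subspace of those that vanish outside $E$.

**Lemma 3.** *Let $V$ be the column space of $S$. There is a function $w\ge0$ whose support $X'$ has $\mu(X')\ge1/2$, such that the orthogonal projection $K$ of $L^2(m)$ onto $\{wf:f\in V\}$ satisfies $K(x,x)\le3$ for all $x$.*

*Proof.* Choose $Z\subseteq X$ maximizing $\dim V_Z-2m(Z)$. The maximum is non-negative, so $m(Z)\le r/2$. Let $X'=X\setminus Z$, and let $V'$ be the restriction of $V$ to $X'$. By maximality, every $E\subseteq X'$ satisfies
$$\dim V'_E=\dim V_{Z\cup E}-\dim V_Z\le2m(E).\tag{4}$$

If $V'=0$, take $w=1_{X'}$. Otherwise, fix a basis of $V'$, and let $v_x$ be the vector of values of the basis functions at $x$. For $t\in(-\infty,0]^{X'}$, put
$$\Psi(t)=\log\det\Big(\sum_xe^{t_x}v_xv_x^*\Big)-2\sum_xm(x)t_x .$$

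We claim that $\Psi$ is bounded below. Choose a basis $\{v_x\}_{x\in I}$ greedily, in decreasing order of $t_x$. For $u>0$, the set $I$ has exactly $\dim V'_{\{t<-u\}}$ elements in $\{t<-u\}$. Applying (4) and integrating over $u$ gives
$$\sum_{x\in I}t_x\ge2\sum_xm(x)t_x .$$
By the Cauchy–Binet formula, $\Psi(t)\ge\log|\det(v_x)_{x\in I}|^2$. There are finitely many bases, so the claim follows.

Take $t$ with $\Psi(t)\le\inf\Psi+\frac13\min_xm(x)^2$. Define $w$ on $X'$ by $w(x)^2m(x)=e^{t_x}$, and set $w=0$ elsewhere. Then
$$\partial_x\Psi(t)=m(x)K(x,x)-2m(x).$$
The determinant is affine in $e^{t_x}$ with non-negative coefficients, so $0\le\partial_x^2\Psi\le1$ everywhere. If $K(x,x)>3$, lowering $t_x$ by $m(x)$ would decrease $\Psi$ by more than $m(x)^2/2$, which is impossible. ∎

We fix this $K$. Let $f_y$ be column $y$ of $S$ multiplied by $w$, and let $G$ be the operator with kernel $|K(x,x')|^2$. By the Schur product theorem, $G$ is positive semidefinite. Since $K$ is a projection, $\int|K(x,x')|^2dm(x')=K(x,x)\le3$. Therefore
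$$\|G\|\le3,\qquad \operatorname{tr}G=\int K(x,x)^2\le3r,\qquad m(N(x))\le3/\zeta^2=192T^2 .\tag{5}$$

We now count the two-step walks.

**Lemma 4.** *$\mathbb E_{y\sim\nu}\,\mathcal E(Z_y)\le8\lambda^2$.*

*Proof.* Write $1_{Z_y}=g_y+h_y$, where $g_y=B_0(\cdot,y)$ and $h_y(x)=(d(x)+d(y)-\bar d)/r$. As $G$ is positive semidefinite,
$$\mathcal E(Z_y)=\langle1_{Z_y},G1_{Z_y}\rangle\le2\langle g_y,Gg_y\rangle+2\langle h_y,Gh_y\rangle .$$

By Lemma 2(3), every real function $f$ satisfies
$$\mathbb E_y\Big(\int fg_y\Big)^2\le\lambda^2\,\mathbb E_\mu f^2=\frac{\lambda^2}r\int f^2 .$$
Applying this to an orthonormal eigenbasis of $G$ gives
$$\mathbb E_y\langle g_y,Gg_y\rangle\le(\lambda^2/r)\operatorname{tr}G\le3\lambda^2.$$
By Lemma 2(2), $\mathbb E_y\int h_y^2\le8T^2/r$. Hence $\mathbb E_y\langle h_y,Gh_y\rangle\le24T^2/r\le1$. The total is at most $6\lambda^2+2\le8\lambda^2$. ∎

The following lemma analyzes the alternation in line 4 of Algorithm 1.

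**Lemma 5.** *There are a set $\Lambda\subseteq X$ with $|\Lambda|\le rT^2$ and a set of* good *columns of $\nu$-measure at least $1/2$ with the following property. Each good $y$ has a set $a(y)\subseteq\Lambda$ of size at most $J$ such that*
$$m(Z_y)\le2T,\qquad\mathcal E(Z_y)\le\kappa,\qquad\|K_{Z_y\setminus N(a(y))}\|\le1/2 .$$

*Proof.* By Lemma 2(2), Lemma 4 and Markov's inequality, the first two conditions hold outside a set of columns of measure at most $e^{-T/\lambda}+1/4\le3/8$. Fix a column $y$ satisfying them.

Suppose that $E\subseteq Z_y$ and $\|K_E\|>1/2$. Let $\varphi$ be a top unit eigenfunction of $K_E$, which is supported on $E$. The eigenvalue equation and Cauchy–Schwarz give, for $x\in E$,
$$|\varphi(x)|^2\le4\int_E|K(x,x')|^2dm(x')\le12 .\tag{6}$$

We have $\langle\varphi,K\varphi\rangle>1/2$. Entries of $K$ of magnitude below $\zeta$ contribute at most $\zeta(\int|\varphi|)^2\le\zeta\,m(E)\le1/4$ to this inner product. Put $\psi(x)=\int_{N(x)}|\varphi|^2$. Cauchy–Schwarz on the remaining entries gives
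$$\frac14\le\Big(\int|\varphi|^2\psi\Big)^{1/2}\mathcal E(E)^{1/2},\qquad\text{so}\qquad\int|\varphi|^2\psi\ge\frac1{16\kappa}=2\beta .$$
Since $\psi\le1$, we get $\int_{\{\psi\ge\beta\}}|\varphi|^2\ge\beta$. By (6), $\mu\{\psi\ge\beta\}\ge\beta/(12r)$.

In round $j$, the set $E$ depends only on the earlier pools. So $\Lambda_j$ contains an $x$ with $\psi(x)\ge\beta$, except with probability at most $e^{-\beta T/12}$. By (6), removing $N(x)$ from $E$ lowers the energy by at least
$$\int_{N(x)\cap E}\int_E|K|^2\ \ge\ \frac14\int_{N(x)}|\varphi|^2\ \ge\ \frac\beta4 .$$
Since $J\beta/4\ge\kappa$, we reach $\|K_E\|\le1/2$ within $J$ successful rounds.

The probability of giving up on $y$ is at most $Je^{-\beta T/12}\le1/8$, by (3). Hence some choice of pools gives up on a set of columns of measure at most $1/8$. Its union has size at most $J\lceil rT\rceil\le rT^2$. ∎

Next we confine the removed parts. This is where we use that $(\mu,\nu)$ is a global minimizer.

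**Lemma 6.** *There are a distribution $\nu'$ on good columns and a set $H\subseteq X$ such that $\|K_{Z_y\setminus H}\|\le1/2$ for every $y$ in the support of $\nu'$. With $p(x)=\nu'\{y:x\in Z_y\}$, they satisfy*
$$D(\nu')\le\frac{32T}\lambda,\qquad m(H)\le qrT^5,\qquad\int_{\{p\ge T^4/r\}}p\le32\lambda J\ell .$$

*Proof.* Draw $y\sim\nu$. Let $Q$ contain each element of $\Lambda$ with probability $q$, independently of each other and of $y$. Set $\omega=a(y)\cup Q$ if $y$ is good, and $\omega=\bot$ otherwise. Let $\nu_\omega$ be the conditional law of $y$ given $\omega$, and let $p_\omega$ be its load. Then $\mathbb E\nu_\omega=\nu$.

Let $\pi$ be the equal mixture of the point mass at $\bot$ and the law of $Q$. We have $\Pr(\omega\mid y)\le2q^{-J}\pi(\omega)$. So the mutual information $I(\omega;y)$ is at most $2J\ell+\log2\le3J\ell$, and
$$\mathbb E\,D(\nu_\omega)=D(\nu)+I(\omega;y)\le D(\nu)+3J\ell .\tag{7}$$

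For $\omega\ne\bot$, put
$$R_\omega=\{p_\omega\ge T^4/r\},\qquad \theta=\mu(R_\omega),\qquad \Delta_\omega=\int_{R_\omega}p_\omega .$$
Here $\nu_\omega$ is supported on good columns, so $\int p_\omega\le2T$ and $\theta\le2/T^3$. Let $\mu_\omega$ be $\mu$ conditioned on avoiding $R_\omega$. Then
$$r\,\mathbb E_{\mu_\omega\times\nu_\omega}B=\frac{\int p_\omega-\Delta_\omega}{1-\theta}\le\int p_\omega-\Delta_\omega+\frac12 .$$
By the formula for $\mu$ and the second moment bound in Lemma 2(2),
$$\begin{aligned}\lambda D(\mu_\omega)-\lambda D(\mu)&=\lambda\log\frac1{1-\theta}+\mathbb E_\mu d-\mathbb E_{\mu_\omega}d\\&\le2\lambda\theta+\mathbb E_\mu[d\,1_{R_\omega}]\\&\le2\lambda\theta+2T\sqrt\theta\le\frac12 .\end{aligned}$$

For $\omega=\bot$, put $\mu_\omega=\mu$ and $\Delta_\omega=0$. We average over $\omega$, using (7) and $\mathbb E\int p_\omega=\bar d$. By minimality,
$$\Phi(\mu,\nu)\le\mathbb E\,\Phi(\mu_\omega,\nu_\omega)\le\Phi(\mu,\nu)-\mathbb E\Delta_\omega+3\lambda J\ell+1 .$$
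Thus $\mathbb E\Delta_\omega\le4\lambda J\ell$.

By (3), (7) and Lemma 2(1), we also have $\mathbb E\,D(\nu_\omega)\le4T/\lambda$. With the convention $|\bot|=0$, we have $\mathbb E|\omega|\le J+qrT^2\le2qrT^2$.

Each of these three non-negative variables exceeds eight times its bound with probability at most $1/8$, whereas $\Pr(\omega\neq\bot)\ge1/2$. Fix an $\omega\ne\bot$ for which none of them does. Set $\nu'=\nu_\omega$ and $H=N(\omega)$. By (5),
$$m(H)\le192T^2\cdot16qrT^2\le qrT^5.$$
Every $y$ in the support of $\nu'$ has $a(y)\subseteq\omega$, so the norm bound follows from Lemma 5. ∎

We can now choose the scale.

**Lemma 7.** *There is an integer $k$ with $qrT^6\le k\le r/T^6$ such that*
$$m(X_{\rm hi})\le10^{-5}k,\qquad k\int_{X_{\rm lo}}p^2\le10^{-5},\qquad\mathbb E_{y\sim\nu'}\mathcal E(Z_y\cap X_{\rm mid})\le\ell^{-3/4}.$$

*Proof.* The endpoints of the interval have ratio $e^{2\ell}/T^{12}\ge2^\ell$. So the interval contains $\ell$ consecutive powers of two. Let $k$ be uniform among them, and put $R=\{p\ge T^4/r\}$.

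We always have $X_{\rm hi}\subseteq R$. Summing over powers of two gives $\sum_{k>b/p}1/k\le2p/b$. By Lemma 6,
$$\mathbb E_k\frac{m(X_{\rm hi})}k\le\frac2{b\ell}\int_Rp\le\frac{64\lambda J}b<10^{-6}.$$

Similarly, $\sum_{k<1/(bp)}k\le2/(bp)$. We use this on $R$. Outside $R$ we use $p<T^4/r$ and $\int p\le2T$. This gives
$$\mathbb E_k\Big[k\int_{X_{\rm lo}}p^2\Big]\le\frac2{b\ell}\int_Rp+\frac r{T^6}\cdot\frac{T^4}r\cdot2T<10^{-6}.$$

Each row belongs to $X_{\rm mid}$ for at most $2\log_2b+1$ values of $k$. For a good column $y$, it follows that
$$\mathbb E_k\,\mathcal E(Z_y\cap X_{\rm mid})\le\mathbb E_k\int_{Z_y\cap X_{\rm mid}}\int_{Z_y}|K|^2\le\frac{\kappa(2\log_2b+1)}\ell\le\frac{\ell^{-3/4}}{10}.$$

By Markov's inequality, each of the three conclusions fails with probability at most $1/10$. So some $k$ satisfies all of them. ∎

It remains to prove the main estimate.

*Proof of Lemma 1.* Let $\Pi$ be the orthogonal projection onto the span of $f_{y_1},\dots,f_{y_k}$. Put
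$$Z=\bigcup_iZ_{y_i},\qquad E_i=(Z_{y_i}\cap X_{\rm lo})\setminus H.$$
The diagonal $\Pi(x,x)$ is non-negative, has integral $s$, and vanishes outside $Z$. Therefore
$$s\le\int_{H\cup X_{\rm hi}}\Pi(x,x)+\int_{X_{\rm mid}}\Pi(x,x)+\sum_i\int_{E_i}\Pi(x,x).\tag{8}$$
We bound the three terms in turn.

*First term.* Since $\Pi(x,x)\le K(x,x)\le3$, this term is at most $3\,m(H\cup X_{\rm hi})$.

*Second term.* Let $F=K1_{X_{\rm mid}\setminus Z}K$. Since $\Pi K=\Pi$ and $\Pi(x,x)=0$ outside $Z$, we have $\operatorname{tr}(\Pi F)=0$.

A row $x\in X_{\rm mid}$ has $p(x)\le b/k\le1/2$. It therefore avoids $Z$ with probability $(1-p(x))^k\ge e^{-2b}$. Hence $\mathbb EF\succeq e^{-2b}K1_{X_{\rm mid}}K$, and
$$\int_{X_{\rm mid}}\Pi(x,x)\le e^{2b}\operatorname{tr}\big(\Pi(\mathbb EF-F)\big)\le e^{2b}\sqrt k\,\|F-\mathbb EF\|_F .$$

Let $F_i$ be defined like $F$, with $y_i$ omitted. Then $F_i-F=K1_EK$ for some $E\subseteq Z_{y_i}\cap X_{\rm mid}$, so
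$$\|F_i-F\|_F^2=\mathcal E(E)\le\mathcal E(Z_{y_i}\cap X_{\rm mid}).$$
The Efron–Stein inequality [BLM13, Theorem 3.1] states that a function $\xi$ of independent variables satisfies $\operatorname{Var}\xi\le\sum_i\mathbb E(\xi-\xi_i)^2$, whenever each $\xi_i$ is a function of the variables other than the $i$-th. Applying it to each real coordinate of $F$ gives
$$\mathbb E\|F-\mathbb EF\|_F^2\le k\,\mathbb E_y\mathcal E(Z_y\cap X_{\rm mid}).$$
So the second term has expectation at most $ke^{2b}\big(\mathbb E_y\mathcal E(Z_y\cap X_{\rm mid})\big)^{1/2}$.

*Third term.* Define $\Gamma:L^2(m)\to\bigoplus_iL^2(m)$ by $\Gamma f=(1_{E_i}Kf)_i$. The term equals $\operatorname{tr}(\Pi\Gamma^*\Gamma)$, which is at most the sum of the $s$ largest eigenvalues of $\Gamma\Gamma^*$.

The diagonal blocks of $\Gamma\Gamma^*$ are the operators $K_{E_i}$, each of norm at most $1/2$. Let $O$ be the off-diagonal part. Then the sum of the $s$ largest eigenvalues is at most $s/2+\sqrt s\,\|O\|_F$. By independence and $\|G\|\le3$,
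$$\mathbb E\|O\|_F^2=\sum_{i\ne j}\mathbb E\langle1_{E_i},G1_{E_j}\rangle\le k^2\langle p1_{X_{\rm lo}},G(p1_{X_{\rm lo}})\rangle\le3k^2\int_{X_{\rm lo}}p^2 .$$
So the third term has expectation at most $\frac12\mathbb Es+k\big(3k\int_{X_{\rm lo}}p^2\big)^{1/2}$.

Taking expectations in (8) and moving $\frac12\mathbb Es$ to the left proves the lemma. ∎

*Proof of Theorem 2.* Take $\nu'$ and $H$ from Lemma 6, and $k$ from Lemma 7. Then $k\ge T^6\ge2b$ and $m(H)\le k/T$. Lemma 1 and $e^{2b}\le\ell^{1/4}$ give
$$\frac{\mathbb Es}k\le6\Big(\frac1T+10^{-5}\Big)+2\ell^{-1/8}+2\sqrt{3\cdot10^{-5}}\le\frac14 .$$

The dimension $s$ counts the indices $i$ for which $f_{y_i}$ is outside the span of its predecessors. So there are an index $i\le k$ and good columns $y_1,\dots,y_{i-1}$ such that
$$Y^*=\{y:f_y\in\operatorname{span}(f_{y_1},\dots,f_{y_{i-1}})\}$$
satisfies $\nu'(Y^*)\ge3/4$. Put
$$X^*=X'\setminus\bigcup_{j<i}Z_{y_j}.$$
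Since $w>0$ on $X'$, the matrix $S$ vanishes on $X^*\times Y^*$. Moreover,
$$\mu(X^*)\ge\frac12-\frac{2Tk}r\ge\frac14 .$$

Finally, we return to the uniform measures. For a distribution $\sigma$ on a finite set $W$ and a non-empty $E\subseteq W$, the data processing inequality gives
$$\sigma(E)\log\frac{|W|}{|E|}\le D(\sigma)+\log2 .$$
Since $D(\mu)\le T/\lambda$ and $D(\nu')\le32T/\lambda$, both $|X^*|/|X|$ and $|Y^*|/|Y|$ are at least $e^{-50T/\lambda}$. The theorem follows, because $\lambda=c_0(\log\ell)^{1/5}$ and $\log\ell\ge\frac13\log\min\{T,\log r\}$. ∎
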